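# Tensor products and non-solvable base change for polarizable automorphic representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove tensor product functoriality $\mathrm{GL}_n\times \mathrm{GL}_m\to \mathrm{GL}_{nm}$, for all $n$ and $m$, and base change along arbitrary extensions of totally real or CM fields. The results apply to regular algebraic polarizable cuspidal representations whose expected lift is regular and irreducible. In particular, every Hilbert modular form of regular algebraic weight has a base change to every totally real extension. The main new ingredient is a connectedness theorem for Hecke algebras of definite unitary groups with prescribed local types.

## 1. Introduction

Let $F$ be a totally real or CM field. Call a cuspidal automorphic representation $\pi$ of $\mathrm{GL}_n(\mathbb A_F)$ *RAP* if it is regular algebraic and polarizable [BLGGT, §2.1]. To $\pi$, a prime $l$ and an isomorphism $\iota:\overline{\mathbb Q}_l\simeq\mathbb C$ is attached a representation $r_l(\pi)$ of $G_F$. We suppress $\iota$ from the notation. A de Rham representation is *regular* if its Hodge–Tate weights at each embedding are distinct.

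**Theorem A.** *Let $K/F$ be any finite extension of number fields, each totally real or CM. Let $\pi$ and $\sigma$ be RAP representations of $\mathrm{GL}_n(\mathbb A_F)$ and $\mathrm{GL}_m(\mathbb A_K)$. Suppose that*
$$R_l=r_l(\pi)|_{G_K}\otimes r_l(\sigma)$$
*is regular, and is irreducible for $l$ in a set of positive upper Dirichlet density. Then there is a RAP representation $\Pi$ of $\mathrm{GL}_{nm}(\mathbb A_K)$ with $r_l(\Pi)\simeq R_l$ for all $l$. The twist $\Pi\otimes|\det|^{-(n-1)(m-1)/2}$ is the functorial lift of $(\pi,\sigma)$ at every place.*

Irreducibility is usually automatic. Call $\pi$ *primitive* if no $r_l(\pi)$ is induced from a proper open subgroup. Examples are representations with a Steinberg local component, non-dihedral representations of $\mathrm{GL}_2$, and symmetric powers of non-CM Hilbert modular forms.

**Corollary B (tensor products).** *Let $\pi_1,\dots,\pi_k$ be RAP representations over $F$ of any ranks, all but at most one of them primitive. If $\bigotimes r_l(\pi_i)$ is regular, then $\pi_1\boxtimes\dots\boxtimes\pi_k$ exists and is cuspidal.*

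**Corollary C (base change).** *A primitive RAP representation of $\mathrm{GL}_n(\mathbb A_F)$ has a cuspidal base change to every totally real or CM finite extension of $F$.*

**Corollary D (Hilbert modular forms).** *Let $F$ be totally real and let $f$ be any regular algebraic cuspidal representation of $\mathrm{GL}_2(\mathbb A_F)$. Then $f$ has a base change to every totally real or CM finite extension of $F$. Moreover $f\boxtimes\pi$ is automorphic for every RAP $\pi$ over $F$ such that $r_l(f)\otimes r_l(\pi)$ is regular.*

### Previous results

Tensor products of arbitrary cuspidal representations are known for $\mathrm{GL}_2\times\mathrm{GL}_2$ (Ramakrishnan [Ra]) and $\mathrm{GL}_2\times\mathrm{GL}_3$ (Kim–Shahidi [KS]). Dieulefait [D2] treated regular products of level one modular forms. Arias-de-Reyna, Dieulefait and Pérez [ADP] proved the case of Theorem A in which $F=K=\mathbb Q$, $\pi$ is a modular form of level one, $\sigma$ has level prime to $3$, and irreducibility holds with density one. Newton and Thorne [NT] proved a lifting theorem for tensor products, and used it to establish symmetric power functoriality for Hilbert modular forms.

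Base change is known for solvable Galois extensions (Langlands; Arthur–Clozel [AC]). For $\mathrm{GL}_2$ it is also known for cubic extensions [JPSS], and from $\mathbb Q$ to totally real fields for holomorphic forms (Dieulefait [D1]).

The proofs in [ADP, D1, D2] use explicit chains of congruences between modular forms over $\mathbb Q$. Dieulefait and Pacetti [DP] conjectured that any two Hilbert modular forms are joined by a chain of congruences to which lifting theorems apply, and observed that base change would follow. After a solvable extension, we construct such chains between automorphic representations of any rank $n\ge3$. The cases $n\le2$ of Theorem A reduce to these.

### Method

Mazur proved that the Hecke algebra of weight two and prime level has connected spectrum [Ma, II.10.6]. Theorem 6.1 is an analogue for definite unitary groups in which supercuspidal types are *prescribed*, so that every residual representation in a chain is irreducible. An idempotent in the Hecke algebra is an integral matrix all of whose conjugates are orthogonal projections. It is therefore diagonal, as in the Eichler–Kneser theorem on orthogonal decompositions of lattices. Strong approximation then makes it scalar.

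This gives no control on the primes in the chain, so we need a lifting theorem at every prime. Two kinds of prime are not covered by the usual theorems.

* Small primes, including $2$, are treated in Theorem 5.1 by patching with fixed determinant.
* Primes below the prescribed types are treated in Proposition 3.3, by adapting an argument of Le, Le Hung, Levin and Morra [LLHLM].

As in [ADP], the chain ends at an automorphically induced representation. The use of auxiliary primes to enlarge residual images comes from [KW] and [KLS]. We do not treat irregular lifts, and we do not prove non-solvable descent.

## 2. Conventions and quoted results

A Galois representation is *automorphic* if it is $r_l(\Pi)$ for a RAP $\Pi$. For a compatible system this is independent of $l$, and it is preserved by twisting by algebraic characters. A bar denotes semisimplified reduction. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$.

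For a CM field $F$, a place is *split* if it is split over $F^+$. A *RACSDC* representation is a regular algebraic cuspidal $\pi$ with $\pi^c\simeq\pi^\vee$. It has *weight $0$* if its Hodge–Tate weights are $\{0,\dots,n-1\}$ at every embedding. It is *Steinberg at $w$* if $\pi_w$ is an unramified twist of the Steinberg representation. We write $\sim$ for the relation of lying on a common component of a local lifting ring, potentially crystalline above $l$ [BLGGT, §§1.3–1.4].

**(G)** The representation $r_l(\pi)$ satisfies local–global compatibility at all finite places, and its Weil–Deligne representations are pure. If $\pi$ is RACSDC, the pairing giving $r_l(\pi)^c\simeq r_l(\pi)^\vee\varepsilon^{1-n}$ is symmetric. See [BLGGT, Theorem 2.1.1] and [Ca].

**(S)** A polarized representation that stays irreducible over a solvable CM extension is automorphic if and only if its restriction is. If the induction of an irreducible $r$ from a cyclic CM extension is automorphic, so is $r$. Solvable CM extensions can be chosen linearly disjoint from a given finite extension, with arbitrarily large completions at finitely many finite places. See [BLGGT, Lemmas 2.2.2 and 2.2.4, and §A.2].

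**(I)** Let $\{r_l\}$ be a regular compatible system over $F$. The field cut out by the component group of the Zariski closure of the image is independent of $l$. For $l$ outside a set of density zero, if $r_l$ is irreducible then so is $\bar r_l|_{G_{F(\zeta_l)}}$. See [BLGGT, Lemma 5.3.1 and Proposition 5.3.2].

In the next three statements $F$ is CM, $\pi$ is RACSDC of rank $d$, $l>2(d+1)$, $\zeta_l\notin F$, and $\bar r_l(\pi)|_{G_{F(\zeta_l)}}$ is irreducible. In the first two, $\rho$ is an almost everywhere unramified lift of $\bar r_l(\pi)$ with $\rho^c\simeq\rho^\vee\varepsilon^{1-d}$.

**(PD)** If $\rho$ is regular, and $\rho$ and $r_l(\pi)$ are potentially diagonalizable above $l$, then $\rho$ is automorphic [BLGGT, Theorem 4.2.1]. Fontaine–Laffaille representations are potentially diagonalizable, and the property is preserved by restriction and tensor products.

**(M)** If $\rho\sim r_l(\pi)$ at every finite place, then $\rho$ is automorphic [T1, Theorem 7.1 and appendix], [T2, Theorem 5.1].

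**(P)** Suppose $r_l(\pi)$ is potentially diagonalizable above $l$. Let $S$ be a finite set of split places, stable under $c$, containing the places above $l$ and those where $\pi$ ramifies. At one place $v$ of each conjugate pair in $S$, choose a lift $\rho_v$ of $\bar r_l(\pi)|_{G_{F_v}}$, regular and potentially diagonalizable if $v\mid l$. Then there is a RACSDC $\pi'$, unramified outside $S$, with $\bar r_l(\pi')\simeq\bar r_l(\pi)$ and $r_l(\pi')|_{G_{F_v}}\sim\rho_v$ [BLGGT, Theorem 4.4.1].

If $v\mid l$ and $\rho_v$ is crystalline, then $\pi'_v$ is unramified. For $v\nmid l$ our lifts always satisfy $\mathrm{Hom}(\rho_v,\rho_v(1))=0$. Then $\pi'_v$ has the inertial type and monodromy of $\rho_v$ [BLGGT, Lemmas 1.3.2 and 1.3.4].

A representation is *Lie irreducible* if it is irreducible on every open subgroup. If $\pi$ is Steinberg somewhere, then every $r_l(\pi)$ is Lie irreducible, because the monodromy operator there has a single Jordan block.

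**Lemma 2.1.** *Let $V$ and $W$ be de Rham representations of $G_K$, with $V$ Lie irreducible and $W$ irreducible. If $V\otimes W$ is regular, then it is irreducible.*

*Proof.* Let $G$ be the Zariski closure of the image in $\mathrm{GL}(V)\times\mathrm{GL}(W)$. The Hodge–Tate cocharacter factors through the reductive group $G^0$, so the weights of $G^0$ on $V\otimes W$ have multiplicity one.

Suppose a simple factor of $G^0$, with a root $\alpha$, acts non-trivially on both $V$ and $W$. Then $V$ has weights $\mu,\mu+\alpha$ and $W$ has weights $\nu,\nu+\alpha$. So $\mu+\nu+\alpha$ occurs twice, a contradiction.

Hence $V\otimes W_i$ is $G^0$-irreducible for each $G^0$-constituent $W_i$ of $W$. These summands are pairwise non-isomorphic, and $G$ permutes them transitively. ∎

## 3. Potential connectedness of local representations

Let $L/\mathbb Q_l$ be finite, and let $p$ be any prime. Call $r:G_L\to\mathrm{GL}_d(\overline{\mathbb Q}_p)$ *pure* if it is continuous, is de Rham when $l=p$, and has pure Weil–Deligne representation. Throughout, $\mathcal O$ is the ring of integers of a large enough finite extension $E$ of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field $k$.

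An *arc* between pure representations $r,r'$ is a continuous homomorphism $G_{L'}\to1+M_d(\mathfrak m_A)$ having $r|_{G_{L'}}$ and $r'|_{G_{L'}}$ among its specializations. Here $L'/L$ is finite, and $A$ is a complete Noetherian local flat $\mathcal O$-algebra with geometrically integral generic fibre. If $l=p$, we require all specializations to be semistable with the same Hodge–Tate weights. Let $\approx$ be the equivalence relation generated by arcs. Compare [BLGGT, §1.4] and [D3].

By the *lifting ring* we mean its maximal reduced flat quotient if $l\ne p$, and its semistable quotient of given regular weights if $l=p$. With fixed determinant, its generic fibre is equidimensional of dimension
$$d^2-1\quad(l\ne p),\qquad d^2-1+[L:\mathbb Q_p]\,d(d-1)/2\quad(l=p).\tag{3.1}$$
With or without fixed determinant, it is regular at every twist of a pure representation [K1], [BG, §3].

**Lemma 3.1.** *Let $r,r'$ be pure.*

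1. *The relation $\approx$ is preserved by restriction, and by tensoring with a pure representation. If $r'$ is isomorphic to an unramified twist of $r$, then $r\approx r'$.*
2. *We have $r\approx r'$ in each of the following cases.*
   * *(a) $l\neq p$, and both are potentially unramified or both are Steinberg.*
   * *(b) $l=p$, and both are Steinberg of weight $0$.*
   * *(c) $l=p>d+1$, $L/\mathbb Q_p$ is unramified, both are crystalline of weight $0$, and they have lattices with isomorphic reductions.*
3. *If $r\approx r'$, then over every sufficiently large $L'$ they lie on a common geometric component of the lifting ring of the trivial representation. The same holds with fixed determinant if $\det r=\det r'$. It also holds for the crystalline ring if $l=p$ and $r$ is potentially crystalline.*

*Proof.* Consider a continuous family of representations whose entries are polynomials of bounded degree in $E[T]$. On an open subgroup it is trivial modulo $p\mathcal O[T]$. Provided the semistability condition holds, it therefore gives an arc over $\mathcal O[[T]]$ between its fibres at $T=0$ and $T=p$.

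(1) Arcs can be restricted and tensored. For unramified twists, use the character $\mathrm{Frob}\mapsto1+T$. If $r'=grg^{-1}$, scale $g$ to have determinant $1$ and write it as a product of elementary matrices. This gives $g(T)\in\mathrm{SL}_d(E[T])$ with $g(0)=1$ and $g(p)=g$, and we use the family $g(T)rg(T)^{-1}$.

(2) In case (a), use the formally smooth unramified lifting ring, or part (1). In case (c), use the formally smooth Fontaine–Laffaille lifting ring [CHT, §2.4.1].

In case (b), the kernels of the powers of the monodromy operator are weakly admissible. So after twisting and conjugating, $r$ and $r'$ are upper triangular with diagonal $(1,\varepsilon^{-1},\dots,\varepsilon^{1-d})$. We join them by a polynomial family with this diagonal, constructed one superdiagonal at a time.

The obstruction to constructing the $j$-th superdiagonal lies in $H^2(G_L,E(j))^{d-j}\otimes E[T]$. This group is zero for $j\ge2$. For $j=1$ there is no obstruction, since the diagonal is itself a representation. The choices form a torsor under $Z^1(G_L,E(j))^{d-j}\otimes E[T]$, so adding a cocycle linear in $T$ gives the prescribed fibres at $T=0$ and $T=p$. All fibres are ordinary, hence semistable [Ne, Proposition 1.28].

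(3) Over a large $L'$ each arc lies in one component, and each endpoint lies on only one component. This proves the first assertion. The crystalline ring has the same dimension as the semistable ring and is a union of its components, which proves the last.

Suppose $\det r=\det r'$. For each arc, let $\xi$ be its determinant divided by $\det r$. After enlarging $L'$, all the $\xi$ are unramified. If $l\ne p$, this is because $\xi$ has finite order on inertia. If $l=p$, it is because each specialization of $\xi$ is semistable of weight zero.

Pass to the unramified extension of $L'$ of degree $d$, and twist each arc by the unramified character $\mathrm{Frob}_{L'}^d\mapsto\xi(\mathrm{Frob}_{L'})^{-1}$. The new arcs have determinant $\det r$ and still form a chain from $r$ to $r'$. Their endpoints are twists of pure representations, so the first argument applies. ∎

### Tame types of fixed order

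It is shown in [LLHLM] that tamely potentially crystalline lifting rings at semisimple points are domains when the type avoids an inexplicit hypersurface. We need all Galois conjugates of a type at once, so that statement does not suffice. We rerun their spreading-out argument with the order of the type fixed.

**Lemma 3.2.** *Let $A=\mathbb Z[1/b]$. Let $R=\bigoplus_{i\ge0}R_i$ be a finitely generated graded domain with $R_0=A$, and let $y\in R$ be homogeneous of positive degree. Suppose $R[1/y]$ is smooth over $A[y^{\pm1}]$ with geometrically integral generic fibre. For a prime $q\nmid b$ and a coefficient ring $\mathcal O\supset\mathbb Z_q$, let $C$ be the completion of $R\otimes_{A[y],\,y\mapsto-q}\mathcal O$ at the vertex $(\varpi,R_{>0})$. Then for all large $q$ and all large enough $\mathcal O$, the ring $C[1/q]$ is a domain.*

*Proof.* Let $e$ be divisible by all multiplicities in the divisor of $y$ on the normalization of $R_{\mathbb Q}$. Let $R'$ be the normalization of the domain $R[x]/(x^e-y)$. It is finite over $R$ and non-negatively graded. We have $R'_0=A$, because $\mathbb Q$ is algebraically closed in the fraction field of $R'$.

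By Abhyankar's lemma, $R'_{\mathbb Q}/x$ is generically reduced. By normality it has no embedded primes, so it is reduced. Hence for large $q$ the sequence $(x,q)$ is regular in $R'$, and $R'/(x,q)$ is geometrically reduced.

Take $\mathcal O$ containing an $e$-th root of $-q$, and put $R'_{\mathcal O}=R'\otimes_{A[x]}\mathcal O$. This ring is flat over $\mathcal O$, with reduced special fibre and smooth generic fibre, so it is normal. It is finite over $R\otimes_{A[y]}\mathcal O$ and has the same generic fibre. Its only point above the vertex is $(\varpi,R'_{>0})$. Its completion $C'$ at that point is a normal domain, and $C[1/q]=C'[1/q]$. ∎

**Proposition 3.3.** *Given $n$ and $t$, there is $q_0(n,t)$ such that the following holds for all primes $q>q_0(n,t)$. Let $\tau$ be a tame inertial type for $\mathbb Q_q$ that is a sum of $n$ distinct characters of order dividing $t$. Let $r,r':G_{\mathbb Q_q}\to\mathrm{GL}_n(\overline{\mathbb Q}_q)$ be pure and potentially crystalline, of weight $0$ and type $\tau$, with $\bar r\simeq\bar r'$. Then $r\approx r'$.*

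*Proof.* Dualize to match the sign conventions of [LLHLM], and put $\eta=(n-1,\dots,0)$. In terms of a fundamental character $\omega_f$, write
$$\tau=\bigoplus_i\omega_f^{(q^f-1)c_i/t},\qquad t>c_1>\dots>c_n\ge0.$$
Then $\tau$ has a lowest alcove presentation $(s,\mu)$ with $\mu+\eta=(\lfloor qc_i/t\rfloor)_i$. Its depth in the alcove tends to infinity with $q$.

The parameter $\mathbf a_\tau$ of the local model [LLHLM, §7.3] consists of the exponents of $\omega_f$ divided by $1-q^f$. It is thus a permutation of $(-c_i/t)_i$, and ranges over a finite subset of $\mathbb Q^n$ independent of $q$.

We use two facts from [LLHLM]. Neither requires their inexplicit genericity condition; see their §§1.3–1.4.

* *The model* [LLHLM, §§3.2–3.4]. The local model $M(\eta,\nabla_{\mathbf a})$ is the flat closure of the fibre at $y=-q$ of a scheme over $\mathbb Z[1/(t\,n!)][y]$. That scheme is the closure of its part over $y\ne0$, which is a constant family of flag varieties. Each of the finitely many torus-fixed points $\tilde z$ over $y=0$ has an affine chart that is contracted to $\tilde z$ by a $\mathbb G_m$-action scaling $y$. So these charts satisfy the hypotheses of Lemma 3.2.

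* *The comparison* [LLHLM, Theorem 7.3.2 and its proof]. Suppose the depth of $\mu$ exceeds a constant depending only on $n$. Then a torus torsor over each chart of the stack $\mathcal X^{\eta,\tau}$ embeds in a torus torsor over the corresponding chart of the model, as a closed formal subscheme of the same dimension. A semisimple $\bar\rho$ maps to a point above some $\tilde z$.

Let $\bar\rho$ be semisimple with $R^{\eta,\tau}_{\bar\rho}\neq0$. This lifting ring is versal for $\mathcal X^{\eta,\tau}$. Hence a power series ring over it is a quotient, of full dimension, of a power series ring over the flat quotient of a ring $C$ as in Lemma 3.2. Only finitely many graded rings occur. So for large $q$, the ring $R^{\eta,\tau}_{\bar\rho}[1/q]$ is geometrically integral.

After enlarging $\mathcal O$, both $r$ and $r'$ have lattices with the same semisimple reduction $\bar\rho$. The universal lifting over $R^{\eta,\tau}_{\bar\rho}$ then gives an arc. ∎

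## 4. Large residual images

Let $d\ge3$. A finite subgroup $\Gamma\subset\mathrm{GL}_d(\overline{\mathbb F}_p)$ is *$B$-large* if it has a normal subgroup $H$ conjugate to $\mathrm{SL}_d(\mathbb F)$ or $\mathrm{SU}_d(\mathbb F)$ with $|\mathbb F|\ge B$. Then $\Gamma/H$ is solvable, since the centralizer of $H$ is scalar and $\mathrm{Out}(H)$ is solvable. The following is a variant of [KLS, Theorem 2.2].

**Lemma 4.1.** *There is $D=D(d,B)$ such that $\Gamma$ is $B$-large whenever:*

1. *every normal subgroup of $\Gamma$ of index at most $D$ is irreducible;*
2. *the eigenvalues $\alpha_1,\dots,\alpha_d$ of some $g\in\Gamma$ satisfy no relation $\prod\alpha_i^{k_i}=1$ with $0<\max|k_i|\le D$.*

*Proof.* We may take $g$ semisimple. By [LP, Theorem 0.2], $\Gamma$ has normal subgroups $\Gamma_1\supset\Gamma_2\supset\Gamma_3$ with the following properties. The index of $\Gamma_1$ divides a constant $J=J(d)$. The group $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $p$. The group $\Gamma_2/\Gamma_3$ is abelian of order prime to $p$, and $\Gamma_3$ is a $p$-group.

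Irreducibility gives $\Gamma_3=1$. The subgroup preserving each isotypic component of $\Gamma_2$ has index at most $d!$, so $\Gamma_2$ is scalar. Thus $H=[\Gamma_1,\Gamma_1]$ is an irreducible central product of quasi-simple groups, and $g^J$ is a scalar multiple of some $h\in H$.

If $h$ were a tensor product of two matrices of size at least $2$, four of its eigenvalues would satisfy $\beta_1\beta_2=\beta_3\beta_4$. This contradicts (2), so $H$ is quasi-simple.

The projective order of $h$ exceeds $D/J$, so for large $D$ the finitely many exceptional groups and covers do not occur. Hence $H$ is a quotient of the fixed points of a Steinberg endomorphism of a simply connected simple group $\mathbf G$. By Steinberg's theorems and the previous paragraph, the given representation is a Frobenius twist of a single restricted irreducible module $L(\lambda)$.

The rank of $\mathbf G$ and the coordinates of $\lambda$ are at most $d-1$. If the rank were less than $d-1$, the differences of the weights of $L(\lambda)$ would satisfy a non-trivial relation with coefficients bounded in terms of $d$. This again contradicts (2). So the image of $\mathbf G$ is an irreducible connected subgroup of $\mathrm{SL}_d$ containing a maximal torus, and hence is $\mathrm{SL}_d$.

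Therefore $H$ is $\mathrm{SL}_d(\mathbb F)$ or $\mathrm{SU}_d(\mathbb F)$. The field $\mathbb F$ is large because $|H|>D/J$. ∎

Write $\mathfrak{pgl}_N$ for $\mathfrak{gl}_N$ modulo scalars. Call an $N$-dimensional representation over $\overline{\mathbb F}_p$ *rich* if its image has an irreducible perfect normal subgroup $H$, with solvable quotient, such that:

* **(R1)** $H^0(H,\mathfrak{pgl}_N)=H^1(H,\mathfrak{pgl}_N)=0$;
* **(R2)** some $h\in H$ with distinct eigenvalues has a non-zero fixed vector on every $H$-composition factor of $\mathfrak{pgl}_N$.

Richness is preserved by twisting and by solvable base change.

**Lemma 4.2.** *Given $n,m\ge3$ and $p$, there is $B_p$ with the following property. Let $\bar r,\bar s$ be representations of $G_K$ over $\overline{\mathbb F}_p$ of dimensions $n,m$. Suppose $\bar s(G_K)$ is $B$-large, where $B\geq\max(B_p,|\bar r(G_K)|)$.*

1. *If $\bar r$ is irreducible on $G_{K(\zeta_p)}$, so is $\bar r\otimes\bar s$.*
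2. *If $\bar r(G_K)$ is $B_p$-large, then $\bar r\otimes\bar s$ is rich.*

*Proof.* Let $H'\subset\bar s(G_K)$ be the quasi-simple normal subgroup. The normal subgroup $\bar s(\ker\bar r)$ has index at most $B$, so it contains $H'$. Thus the image of $(\bar r,\bar s)$ contains $1\times H'$. Since $H'$ is perfect, so does the image of $G_{K(\zeta_p)}$. This proves (1).

In case (2), let $H\subset\bar r(G_K)$ be the quasi-simple normal subgroup. The last term of the derived series of the image of $(\bar r,\bar s)$ is $H\times H'$. For $B_p$ large we have
$$H^1(H,\overline{\mathbb F}_p)=H^2(H,\overline{\mathbb F}_p)=H^1(H,\mathfrak{gl}_n)=0,$$
and likewise for $H'$ ([GHT, Theorem 11.5], [ADP, Theorem 2.8]). The Künneth formula and the sequence $0\to\overline{\mathbb F}_p\to\mathfrak{gl}_{nm}\to\mathfrak{pgl}_{nm}\to0$ give (R1).

Since $n\ge3$, each composition factor of $\mathfrak{gl}_n$ is trivial or is $\mathfrak{sl}_n$ modulo its scalars. Each has a non-zero vector fixed by the diagonal torus. The same holds for $\mathfrak{gl}_m$. For $B_p$ large there are diagonal $h\in H$ and $h'\in H'$ such that $h\otimes h'$ has distinct eigenvalues. This element satisfies (R2). ∎

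## 5. A lifting theorem at every prime

Thorne's $2$-adic lifting theorem [T2] requires, in even rank, a condition on complex conjugation that we cannot control along a chain. Fixing the determinant removes it.

**Theorem 5.1.** *Let $K$ be a CM field, $N\ge3$, and $p$ any prime. Let $\rho_0=r_p(\Pi)$ with $\Pi$ RACSDC of rank $N$. Let $\rho:G_K\to\mathrm{GL}_N(\overline{\mathbb Q}_p)$ be continuous and almost everywhere unramified, with $\rho^c\simeq\rho^\vee\varepsilon^{1-N}$ by a symmetric pairing. Suppose that $\bar\rho\simeq\bar\rho_0$ is rich, and that $\rho\approx\rho_0$ at every finite place. Then $\rho$ is automorphic.*

*Proof.* By (S), we may make solvable CM base changes.

**Step 1: reductions.** The character $\psi=\det\rho_0/\det\rho$ is residually trivial and has Hodge–Tate weights zero, so it has $p$-power order. Its corestriction to $K^+$ is trivial, since $\psi\psi^c=1$ and $\psi(c^2)=1$.

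Put $X=\mathbb Q_p/\mathbb Z_p$, and let $\delta$ be the character of $K/K^+$. The sequence $0\to X(\delta)\to\mathrm{Ind}\,X\to X\to0$ shows that $\psi$ comes from $H^1(K^+,X(\delta))$. The sequence $0\to X\to\mathrm{Ind}\,X\to X(\delta)\to0$ and Tate's theorem $H^2(K^+,X)=0$ then give $\psi=\phi/\phi^c$, with $\phi$ of $p$-power order.

The field $K(\zeta_{p^\infty})$ has $p$-cohomological dimension at most $1$. So $\phi=\xi^N$ over some $K(\zeta_{p^e})$, with $\xi$ of $p$-power order. After passing to this field and twisting $\rho$ by $\xi/\xi^c$, we have $\det\rho=\det\rho_0$.

After a further base change, we may assume that $K/K^+$ is unramified at all finite places and that $4\mid[K^+:\mathbb Q]$. By Lemma 3.1(3), we may also assume that there is a finite set $S$ of places of $K^+$, split in $K$, such that:

* $S$ contains the places above $p$ and at least one other place;
* $\rho$ and $\rho_0$ are unramified outside $S$;
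* at a chosen place above each $v\in S$, they lie on a common component of the fixed-determinant lifting ring $R_v$.

**Step 2: deformation rings.** A *polarized lift* is a pair $(\rho',A)$, with $A$ symmetric and invertible, such that
$$\rho'(cgc)\,A\,\rho'(g)^t=\varepsilon(g)^{1-N}A.$$
Equivalently, it is a homomorphism from $G_{K^+}$ to the group $\mathcal G_N$ of [CHT, §2.1] with multiplier $\varepsilon^{1-N}\delta^N$. By conjugating and rescaling, we arrange that the pairs attached to $\rho$ and $\rho_0$ are defined over $\mathcal O$, have the same reduction, and have the same $\det A$. We consider only lifts with these values of $\det\rho'$ and $\det A$. First-order lifts are then cocycles of $G_{K^+}$ in $\mathfrak{sl}_N$.

For $v\mid\infty$, the local lifting ring $R_v$ classifies symmetric matrices of given determinant lifting a given $\bar A_v$. It is a flat hypersurface of relative dimension $N(N+1)/2-1$. We claim it is geometrically integral.

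It is formally smooth unless $p=2$ and $\bar A_v$ is alternating. In that case $N\ge4$, and $\det(\bar A_v+Y)-\det\bar A_v$ has no linear term in the symmetric matrix $Y$. In a symplectic basis, its quadratic term restricts on diagonal $Y$ to $y_1y_2+\dots+y_{N-1}y_N$, which is irreducible. So the special fibre of $R_v$ is geometrically integral, and the claim follows.

Let $T=S\cup\{v\mid\infty\}$ and $R_{\rm loc}=\widehat\bigotimes_{v\in T}R_v$. By (3.1) and [BLGHT, Lemma 3.3], $R_{\rm loc}$ is equidimensional of dimension $1+j$, where $j=|T|(N^2-1)$. The point given by $\rho_0$ lies on a unique component, and this component contains the point given by $\rho$.

Let $Q$ be a finite set of places of $K^+$ outside $S$ and split in $K$. Let $R_Q$ classify the deformations of $\bar\rho$ that are unramified outside $S\cup Q$, have determinant $\det\rho_0$, admit a symmetric pairing, and are of type $R_v$ at $v\in S$. Let $R_Q^\square$ classify the corresponding polarized lifts with framings $\alpha_v\in\widehat{\mathrm{SL}}_N$ at $v\in T$, up to conjugation by $\widehat{\mathrm{SL}}_N$. It is an $R_{\rm loc}$-algebra.

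Normalize one framing to be $1$. The choice of a lift in a deformation class, and of the other framings, contributes $j$ free variables. The pairing is then determined up to a scalar with prescribed $N$-th power. Hence $R_Q^\square$ is finite free over $R_Q[[Y_1,\dots,Y_j]]$, of rank independent of $Q$.

**Step 3: Taylor–Wiles places.** The Tate dual of $\mathfrak{sl}_N$ is $W=\mathfrak{pgl}_N(1)$. Put $a=\dim H^1(G_{K^+,T},W)$. We claim that for each $e\geq1$ there is a set $Q=Q_e$ of $a$ places, split completely in $K(\zeta_{p^e})$, such that each $\bar\rho(\mathrm{Frob}_v)$ has distinct eigenvalues and
$$H^1(G_{K^+,T},W)\to\bigoplus_{v\in Q}H^1(K_v^+,W)$$
is injective.

Let $L$ be the extension of $K(\zeta_{p^e})$ cut out by $\bar\rho$. The group $H$ is the last term of the derived series of $\mathrm{Gal}(L/K^+)$. By (R1), $H^i(\mathrm{Gal}(L/K^+),W)=0$ for $i=0,1$. So if a cocycle $z$ has non-zero class, $z(G_L)$ spans a non-zero $H$-submodule of $W$.

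By (R2), this submodule is not contained in $(h-1)W$. Some lift $\tilde h$ of $h$ therefore has $z(\tilde h)\notin(h-1)W$. A place with Frobenius close to $\tilde h$ detects $z$, and the claim follows by Chebotarev.

The relative tangent space of $R_Q^\square$ over $R_{\rm loc}$ has dimension
$$\dim\ker\Big(H^1(G_{K^+,T\cup Q},\mathfrak{sl}_N)\to\bigoplus_{v\in T}H^1(K^+_v,\mathfrak{sl}_N)\Big)+\sum_{v\in T}h^0(K_v^+,\mathfrak{sl}_N)-h^0(K^+,\mathfrak{sl}_N).$$
The dual Selmer group and $H^0(K^+,W)$ both vanish. So the Greenberg–Wiles formula evaluates this as $\sum_{v\in Q}h^0(K_v^+,W)=a(N-1)$. Hence $R_Q^\square$ is a quotient of
$$R_\infty=R_{\rm loc}[[X_1,\dots,X_{a(N-1)}]].$$

At $v\in Q$, the universal deformation is a sum of characters $\gamma_1,\dots,\gamma_N$ whose product is unramified. Their restrictions to inertia make $R_Q$ an $\mathcal O[\Delta_Q]$-algebra, where $\Delta_Q$ is the $p$-part of $\prod_{v\in Q}(k(v)^\times)^N/k(v)^\times$. The quotient of $R_Q$ by the augmentation ideal is $R_\emptyset$.

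**Step 4: Hecke modules.** Let $G/K^+$ be the unitary group in $N$ variables that is compact at infinity and quasi-split at all finite places. Let $Z$ be its centre. Base change and descent for $G$ are provided by [La, Corollary 5.3 and Theorem 5.4]. Consider $\mathcal O$-valued algebraic modular forms on $G$ with the weight *and central character* of a descent of $\Pi$.

Take the level $U$ hyperspecial outside $S$ and Iwahori above $p$. At the other places of $S$, take it so small that the descent has fixed vectors and that its image in $\mathrm{PGL}_N$ is torsion-free. Then
$$g^{-1}G(K^+)g\cap Z(\mathbb A^\infty)U=Z(K^+)\quad\text{for all }g.\tag{5.1}$$

Let $U_0(Q)\subset U$ have Iwahori level at $Q$, and let $U_1(Q)$ be the kernel of $U_0(Q)\to\Delta_Q$. Localize the forms of level $U_1(Q)$ at $\bar\rho$. Localize further at the eigenvalues of the operators $[U_1(Q)\,\mathrm{diag}(\varpi_v1_i,1_{N-i})\,U_1(Q)]$, for $v\in Q$, that correspond to the ordering $\bar\gamma_1,\dots,\bar\gamma_N$. Call the result $M_Q$.

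By (5.1), $M_Q$ is free over $\mathcal O[\Delta_Q]$, and its coinvariants are the same localization at level $U_0(Q)$. By (G) and Carayol's lemma, $R_Q$ acts on $M_Q$ through the unramified Hecke algebra, which is reduced.

A representation contributing to $M_Q$ is an irreducible principal series at $v\in Q$, by (G). The second localization selects exactly one of the $N!$ characters of its Jacquet module. It follows that the two actions of $\Delta_Q$ on $M_Q$ agree, and that $(M_Q)_{\Delta_Q}[1/p]\simeq M_\emptyset[1/p]$ as $R_\emptyset$-modules.

This semisimple module contains only finitely many isomorphism classes of $R_\emptyset$-lattices. After passing to a subsequence of the $Q_e$, we may therefore assume that all the $(M_Q)_{\Delta_Q}$ are isomorphic to one module $M$.

**Step 5: patching.** Put $S_\infty=\mathcal O[[\mathbb Z_p^{a(N-1)}]][[Y_1,\dots,Y_j]]$, and let $\mathfrak a$ be generated by the augmentation ideal of $\mathbb Z_p^{a(N-1)}$. Patch the modules $M_Q\otimes_{R_Q}R_Q^\square$ as in the proof of [K2, Proposition 3.3.1].

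We obtain maps $S_\infty\to R_\infty\twoheadrightarrow R_\emptyset^\square$ whose composite kills $\mathfrak a$. We also obtain an $R_\infty$-module $M_\infty$, finite free over $S_\infty$, with $M_\infty/\mathfrak a\simeq M\otimes_{R_\emptyset}R_\emptyset^\square$.

Since $\dim R_\infty=\dim S_\infty$, the support of $M_\infty$ is a union of components of $\operatorname{Spec}R_\infty$. It contains the point $\rho_0$, so by Step 2 it contains the point $\rho$. Therefore $\rho$ lies in the support of $M$, and is automorphic. ∎

## 6. Connectedness of the Hecke algebra

Let $F$ be a CM field with $F^+\ne\mathbb Q$ and $F/F^+$ unramified at all finite places. Let $\Sigma$ be a finite set of rational primes, all places above which are split.

Let $w$ be a place with $F_w=\mathbb Q_q$. A *cuspidal type* at $w$ is $\bigoplus_{i=0}^{n-1}\chi^{q^i}$, where $\chi$ is a character of $\mathbb F_{q^n}^\times$ with $n$ distinct conjugates. A *principal type* is a sum of $n$ distinct characters of $\mathbb F_q^\times$.

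**Theorem 6.1.** *There is a number field $L_0\supset F$, depending only on $F,n,\Sigma$, with the following property.*

*Let $s\ge1$. Let $w_1,\dots,w_s,w_1',\dots,w_s'$ be places of $F$ above distinct primes that lie outside $\Sigma$ and split completely in $L_0$. If $n$ is even, assume that*
$$s+\#\{\text{places of }F^+\text{ above }\Sigma\}+n[F^+:\mathbb Q]/2\ \text{ is even}.\tag{6.1}$$
*Fix cuspidal types at the $w_i$ and principal types at the $w_i'$. Let $\mathcal A$ be the set of RACSDC representations of $\mathrm{GL}_n(\mathbb A_F)$ of weight $0$ that have these types, are Steinberg above $\Sigma$, and are unramified away from $\Sigma$, the $w_i$, the $w_i'$ and their conjugates.*

*Then any two members of $\mathcal A$ are joined by a chain $\pi_0,\dots,\pi_h$ in $\mathcal A$ such that, for each $i$, $\bar r_{p_i}(\pi_i)\simeq\bar r_{p_i}(\pi_{i+1})$ for some prime $p_i$ and some $\iota_i$.*

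*Proof.* Choose a non-empty finite set $\mathcal U$ of split places of $F$, not above $\Sigma$, that generates the class group. Let $b$ be the product of their norms.

Consider the algebraic numbers $\gamma$ of degree at most $n[F:\mathbb Q]$ such that $b\gamma$ is integral and all conjugates of $\gamma$ have absolute value $1$. There are finitely many. Let $L_0$ contain $F$ and all of them, and be ramified at the primes dividing $b$. We may assume $\mathcal A\neq\emptyset$.

**Step 1: the space of forms.** Let $S_{\mathcal D}$ be the set of places of $F^+$ above $\Sigma$ or below some $w_i$. By (6.1) and [CHT, §3.3], there is a division algebra $\mathcal D$ of degree $n$ over $F$, with an involution of the second kind, whose unitary group $G/F^+$ has the following properties. It is compact at infinity, and quasi-split at the finite places outside $S_{\mathcal D}$. At $v\in S_{\mathcal D}$ it is the unit group of a division algebra.

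Define $U=\prod U_v$ to be maximal compact at $S_{\mathcal D}$, Iwahori below the $w_i'$, and hyperspecial elsewhere. Below $w_i$ the group $U_v$ has quotient $\mathbb F_{q^n}^\times$, and below $w_i'$ it has quotient $(\mathbb F_q^\times)^n$. So the chosen types define a *character* $\chi$ of $U$. Put
$$\mathcal S(\chi)=\{f:G(F^+)\backslash G(\mathbb A^\infty)\to\mathbb C\ :\ f(gk)=\chi(k)f(g)\text{ for }k\in U\}.$$
The Hecke operators at the split places where $U$ is hyperspecial generate a commutative algebra that is stable under adjoints.

We use the following form of base change and descent for $G$. Consider automorphic representations of $G$ that are trivial at infinity and $U_v$-spherical at all inert $v$, and whose component at $w_1$ transfers to a supercuspidal representation. Their base changes are exactly the RACSDC representations of weight $0$ that are unramified at inert places, square-integrable above $S_{\mathcal D}$ and supercuspidal at $w_1$. At split places the local correspondence is the identity or the Jacquet–Langlands correspondence.

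This is the theorem of Clozel and Labesse [CL] combined with the global Jacquet–Langlands correspondence; see also [HT, §§VI.1–2] and [CHT, §3.3]. The assertion at inert places comes from using spherical functions at all of them in the trace identity, which is possible because $F/F^+$ is unramified.

The components of $\chi$ cut out exactly the local conditions defining $\mathcal A$. So the systems of Hecke eigenvalues in $\mathcal S(\chi)$ are those of the members of $\mathcal A$.

**Step 2: the Hecke graphs have no multiple edges.** Let $u\in\mathcal U$ and $\alpha=\mathrm{diag}(\varpi_u,1,\dots,1)\in\mathrm{GL}_n(F_u)$, and write $U\alpha U=\coprod\alpha_iU$. Suppose that
$$\gamma g\alpha_i=g\alpha_jk,\qquad\gamma\in G(F^+),\quad g\in G(\mathbb A^\infty),\quad k\in U.$$
Then $g^{-1}\gamma g=\alpha_jk\alpha_i^{-1}$, so $b\gamma\in\mathcal D$ is integral. All conjugates of $\gamma$ have absolute value $1$, by compactness at infinity. Hence the field $F(\gamma)\subset\mathcal D$ embeds in $L_0$, and $w_1$ splits completely in it.

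But $F(\gamma)\otimes_FF_{w_1}$ lies in the division algebra $\mathcal D_{w_1}$. Therefore $\gamma\in F$. Its determinant is a unit at $u$, so $\gamma$ is a root of unity and lies in $U$. Thus $i=j$.

The same argument shows that $G(F^+)\cap gUg^{-1}=\mu(F)$ for every $g$. Since $\mathcal S(\chi)\ne0$, the character $\chi$ is trivial on $\mu(F)$.

Let $X=G(F^+)\backslash G(\mathbb A^\infty)/U$. For $x\in X$, let $\delta_x\in\mathcal S(\chi)$ be supported on $x$, with value $1$ at a chosen representative. The $\delta_x$ form an orthonormal basis for a suitable Haar measure. In this basis the Hecke operators have entries in $\mathbb Z[\chi]$. By the above, the entry of $T_u=[U\alpha U]$ in position $([g],[g\alpha])$ is a *single* root of unity. In particular it is non-zero.

**Step 3: idempotents are diagonal.** Suppose that $\mathcal A=\mathcal A_1\sqcup\mathcal A_2$, with both parts non-empty and no congruence between them. Let $E\subset\mathbb C$ be a number field containing the values of $\chi$ and all the Hecke eigenvalues. The $\mathcal O_E$-algebra $\mathbb T$ generated by the Hecke operators embeds in $\prod_{\mathcal A}\mathcal O_E$. Let $I_1,I_2$ be the kernels of its projections to the two parts.

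A maximal ideal containing $I_1+I_2$ would give a member of $\mathcal A_1$ and a member of $\mathcal A_2$ whose eigenvalues agree modulo a prime of $E$. By Chebotarev their residual representations would be isomorphic. So $I_1+I_2=\mathbb T$, and $\mathbb T$ contains an idempotent $e\neq0,1$.

The matrix $(e_{xy})$ has algebraic integer entries. For each $\tau\in\mathrm{Aut}(\mathbb C)$, the matrix $\tau(e)$ is an idempotent in the complex Hecke algebra of $\mathcal S(\tau\chi)$. It is normal, hence an orthogonal projection. Therefore
$$\tau(e_{xx})=\sum_y|\tau(e_{xy})|^2\in[0,1].$$
The algebraic integer $e_{xx}(1-e_{xx})$ has all its conjugates in $[0,1/4]$, so it is zero. The displayed identity then gives $e_{xy}=0$ for $x\ne y$. Thus $e$ is multiplication by a function $\phi:X\to\{0,1\}$.

**Step 4: the function $\phi$ is constant.** Since $e$ commutes with $T_u$, Step 2 gives $\phi(g\alpha)=\phi(g)$ for all $g$. As $\alpha$ and $\mathrm{GL}_n(\mathcal O_{F_u})$ generate $\mathrm{GL}_n(F_u)$, the function $\phi$ is right invariant under this group for each $u\in\mathcal U$.

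The derived group of $G$ is simply connected, and it is non-compact at $u$. By strong approximation and the Hasse principle, $\phi$ factors through the reduced norm to
$$\mathrm U_1(F^+)\backslash\mathrm U_1(\mathbb A^\infty)\Big/\mathrm U_1(\widehat{\mathcal O}_{F^+})\prod_{u\in\mathcal U}F_u^\times .$$
By Hilbert's Theorem 90, the map $z\mapsto z/z^c$ makes this group a quotient of $\mathrm{Cl}(F)/\langle\mathcal U\rangle$, which is trivial. So $\phi$ is constant, contradicting $e\ne0,1$. ∎

## 7. Auxiliary primes

**Lemma 7.1.** *Let $L/\mathbb Q$ be finite Galois, and let $a\ge2$ and $M\ge1$ be integers. There is a set of positive density of primes $t$, split completely in $L$, such that $M$ divides the order of $a$ modulo $t$.*

*Proof.* By Kummer theory, the Galois group of $L(\zeta_{M^k},a^{1/M^k})$ over $L(\zeta_{M^k})$ is a subgroup of $\mu_{M^k}$ whose index is bounded independently of $k$. For large $k$ its order is divisible by $M$. If Frobenius at $t$ is a generator, then $a^{(t-1)/M^k}$ has order divisible by $M$ modulo $t$. ∎

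**Lemma 7.2.** *Let $F$ be a CM field. Let $\{\pi_i\}$ be finitely many RACSDC representations of rank $d\geq3$, ramified only at split places and Steinberg at a common place $w_0$. Fix an integer $D\ge1$, a set $\mathcal L$ of primes of density one, and a finite Galois extension $L/\mathbb Q$ containing $F$.*

*There is a prime $t\in\mathcal L$ with $t>(2D+1)^d$ for which the following holds. There exist arbitrarily large distinct primes $q,q'$ split completely in $L$, places $w\mid q$ and $w'\mid q'$, and RACSDC $\pi_i'$ with the weights of $\pi_i$ and with $\bar r_t(\pi_i')\simeq\bar r_t(\pi_i)$, such that:*

1. *at $w$, the $\pi_i'$ have a common cuspidal type, given by a character of order $t$;*
2. *at $w'$, they have the common principal type $\bigoplus_{j=0}^{d-1}\chi'^{(2D+1)^j}$, with $\chi'$ of order $t$;*
3. *away from $w,w'$ and their conjugates, $\pi_i'$ has the inertial types and monodromy of $\pi_i$, and both are unramified above $t$.*

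*Proof.* Each $r_t(\pi_i)$ is irreducible. So by (I), we may apply (P) at all primes $t$ split in $L$ outside a set of density zero.

Let $a$ be the norm of $w_0$. By Lemma 7.1, choose such a $t\in\mathcal L$, large, for which the order of $a$ modulo $t$ is $de$ with $[L:\mathbb Q]\mid e$. Let $g$ be the $e$-th power of an arithmetic Frobenius at $w_0$. Then $g$ acts trivially on $L$, and $\bar\varepsilon(g)$ has order $d$. The eigenvalues of $\bar r_t(\pi_i)(g)$ form a coset of $\mu_d$.

By Chebotarev, there are infinitely many places $w$ of degree one whose Frobenius has these three properties. For such $w\mid q$, the restriction of $\bar r_t(\pi_i)$ to $G_{F_w}$ is induced from an unramified character of $G_{\mathbb Q_{q^d}}$. Lift this character so that on inertia it is a fixed character of order $t$, and induce. Since $q$ has order $d$ modulo $t$, this lift has cuspidal type.

Take $q'$ split completely in $L(\zeta_t)$ and in the fields cut out by the $\bar r_t(\pi_i)$. At $w'$, lift the trivial representation to a sum of characters as in (2). At the remaining places use $r_t(\pi_i)$ itself. Now apply (P). ∎

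**Lemma 7.3.** *Let $K/F$ be finite, let $\Sigma$ be a finite set of primes, and put $D=D(d,B)$. Let $L$ contain all extensions of $K$ of degree at most $D$ that are unramified outside $\Sigma$.*

*Let $\pi$ be RACSDC of rank $d$ over $F$, with places $w,w'$ as in Lemma 7.2 and $t,q,q'\notin\Sigma$. Suppose that at each place not above $\Sigma$, the monodromy of $\pi$ is zero and inertia acts either trivially or through a group of prime order greater than $D$. Then $\bar r_p(\pi)(G_K)$ is $B$-large for every $p\in\Sigma$.*

*Proof.* A normal subgroup of index at most $D$ defines an extension of $K$ that is unramified outside $\Sigma$, by the hypothesis on inertia. The prime $q$ splits completely in this extension. So the subgroup contains the image of a decomposition group at $w$. That image is irreducible, because Frobenius permutes $d$ distinct characters of inertia transitively.

A generator of tame inertia at $w'$ has eigenvalues $\zeta^{(2D+1)^j}$ with $\zeta$ of order $t$. If $0<\max|k_j|\le D$, then $0<|\sum k_j(2D+1)^j|<t$. So Lemma 4.1 applies. ∎

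## 8. Proof of Theorem A

Write $\mathrm P(\pi,\sigma)$ for the assertion that $r_l(\pi)|_{G_K}\otimes r_l(\sigma)$ is automorphic.

### Step 0: reductions

By (I), irreducibility of the $R_l$ is preserved by every extension of $K$ that is linearly disjoint from one fixed finite extension. By (S), we may therefore adjoin a suitable imaginary quadratic field, and assume that $F$ and $K$ are CM.

We may also assume $n,m\ge3$, by Harris's tensor product trick. Choose a suitably disjoint cyclic cubic CM extension $M/F$. Choose a conjugate self-dual algebraic character $\theta$ of $G_M$ whose three Hodge–Tate weights above each embedding of $F$ are far apart [BLGGT, §A.2]. By [AC], $r_l(\pi)\otimes\mathrm{Ind}\,\theta$ is automorphic. Its restriction to $G_K$, tensored with $r_l(\sigma)$, is $\mathrm{Ind}_{KM}^K(R_l\otimes\theta)$. This is regular, and it is irreducible whenever $R_l$ is. If it is automorphic, so is $R_l$, by (S). The same argument applies to $\sigma$.

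After twisting [CHT, Lemma 4.1.4], $\pi$ and $\sigma$ are RACSDC. Put $N=nm$. When applying lifting theorems, we tacitly twist tensor products by a fixed algebraic character so that their multiplier is $\varepsilon^{1-N}$. Their pairings are symmetric, by (G).

Call a prime $l>N^2$ *admissible* for $(\pi,\sigma)$ if:

* $K$, $\pi$ and $\sigma$ are unramified above $l$;
* $r_l(\pi)$ and $r_l(\sigma)$ are in the Fontaine–Laffaille range;
* $\bar R_l|_{G_{K(\zeta_l)}}$ is irreducible.

By (I), admissible primes exist. If $\sigma$ is Steinberg somewhere and every $r_l(\pi)|_{G_K}$ is irreducible, they have density one, by Lemma 2.1. By (PD) we have the following principle.

> $(*)$ Let $l$ be admissible for $(\pi,\sigma)$. Let $\pi',\sigma'$ be congruent to $\pi,\sigma$ modulo $l$ and potentially diagonalizable above $l$, with regular tensor product. Then $\mathrm P(\pi,\sigma)\Leftrightarrow\mathrm P(\pi',\sigma')$.

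By (S), this also holds when $\pi',\sigma'$ are defined over a solvable CM extension that is linearly disjoint from the field cut out by the residual representations and $\zeta_l$.

### Step 1: changing the weights

Choose an admissible $l$. Replace $F$ by a solvable CM extension that is disjoint in this sense, and $K$ by the compositum. We choose the extension so that at all places above $2$, $l$ and the primes where the original $F$, $\pi$ or $\sigma$ ramify, the place is split and $\bar r_l(\pi)$, $\bar r_l(\sigma)$ and $\bar\varepsilon$ are trivial. Then $F/F^+$ is unramified at all finite places, and $F^+\ne\mathbb Q$.

Apply (P) to $\pi$ and to $\sigma$, with the following local lifts:

* above $l$, the lifts $\bigoplus_{i<n}\varepsilon^{-i}$ and $\bigoplus_{i<m}\varepsilon^{-ni}$ respectively;
* above $2$, Steinberg lifts;
* elsewhere, trivial lifts.

By $(*)$, we may now assume that $\pi$ has weight $0$, that the Hodge–Tate weights of $\sigma$ form progressions of difference $n$, and that both are Steinberg above $2$ and unramified elsewhere. The tensor product of $\sigma$ with any rank $n$ representation of weight $0$ is then regular.

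### Step 2: an induced representation

Choose a cyclic CM extension $M/F$ of degree $n$, linearly disjoint from $K$. Choose a character $\theta$ of $G_M$ with $\theta\theta^c=\varepsilon^{1-n}$ whose Hodge–Tate weights above each embedding of $F$ are $0,\dots,n-1$. Then $\mathrm{Ind}\,\theta=r_l(\pi^0)$ for a RACSDC $\pi^0$ of weight $0$.

Cyclic base change and automorphic induction [AC] give $\mathrm P(\pi^0,\sigma)$. After a further solvable base change, disjoint from $KM$, we may assume that $\pi^0$ is unramified everywhere.

### Step 3: Steinberg level at all small and ramified primes

Let $\Sigma_0$ consist of the primes that are at most $N^2$ or ramify in $K$. Choose $l$ split completely in $K$ and admissible for both $(\pi,\sigma)$ and $(\pi^0,\sigma)$. Let $L/\mathbb Q$ be a finite Galois extension containing $K(\zeta_l)$ and the fields cut out by the three residual representations.

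For each $p\in\Sigma_0$, use Lemma 7.1 to choose a prime $p^*\notin\Sigma_0$, split completely in $L$, modulo which the order of $p$ is divisible by $2[L:\mathbb Q]$. Let $E$ be the compositum of the fields $\mathbb Q(\zeta_{p^*})^+$. It is linearly disjoint from $L$, and its residue degree at each $p\in\Sigma_0$ is divisible by $[L:\mathbb Q]$.

Replace $F,K$ by $FE,KE$, and put $\Sigma=\Sigma_0\cup\{p^*:p\in\Sigma_0\}$. The prime $l$ is still admissible, and the places above it are split. Moreover:

* $\Sigma$ contains all primes at most $N^2$ and all primes ramified in $K$;
* all places above $\Sigma$ are split;
* $\bar\varepsilon$ and $\bar r_l(\pi^0)$ are trivial at all places above $\Sigma$;
* $\bar r_l(\pi)$ is trivial at all places above $\Sigma\setminus\{2\}$.

So Steinberg lifts exist at all places above $\Sigma$. By (P) and $(*)$, we may assume that $\pi$ and $\pi^0$ are Steinberg above $\Sigma$ and unramified elsewhere. The new $\pi^0$ is no longer induced, but $\mathrm P(\pi^0,\sigma)$ still holds.

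From now on $F$, $K$, $\Sigma$ and $\sigma$ are fixed.

### Step 4: propagation along one congruence

Let $\mathcal C$ be the set of RACSDC representations of $\mathrm{GL}_n(\mathbb A_F)$ of weight $0$ that are Steinberg above $\Sigma$ and have zero monodromy elsewhere.

**Proposition 8.1.** *Let $\pi_1,\pi_2\in\mathcal C$ with $\bar r:=\bar r_p(\pi_1)\simeq\bar r_p(\pi_2)$. Assume one of the following.*

1. *$p\in\Sigma$, and $\bar r(G_K)$ is $B_p$-large.*
2. *$p\notin\Sigma$, $\bar r|_{G_K}$ is irreducible, $\pi_1$ is unramified at some place above $p$, and $r_p(\pi_1)\approx r_p(\pi_2)$ at all places above $p$.*

*Then $\mathrm P(\pi_1,\sigma)\Leftrightarrow\mathrm P(\pi_2,\sigma)$.*

*Proof.* We first enlarge the image of $\bar r_p(\sigma)$. Put $B=\max(B_p,|\bar r(G_K)|)$. Apply Lemmas 7.2 and 7.3 to $\sigma$ over $K$, with the set of primes $\{2,p\}$, and with $t\ne p$ admissible for both pairs $(\pi_i,\sigma)$. We obtain $\sigma'$ such that $\bar r_p(\sigma')(G_K)$ is $B$-large. If $p\neq2$, then $\sigma'$ is unramified above $p$. By $(*)$, we may replace $\sigma$ by $\sigma'$ in both assertions.

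Let $\rho_i=r_p(\pi_i)|_{G_K}\otimes r_p(\sigma')$. By Lemma 3.1 and the hypotheses, $\rho_1\approx\rho_2$ at every finite place.

In case (1), $\bar\rho_1$ is rich by Lemma 4.2. So Theorem 5.1 applies in both directions.

In case (2), we claim that $\bar r$ is irreducible on $G_{K(\zeta_p)}$. Otherwise Clifford theory gives $\bar r\simeq\bar r\otimes\bar\varepsilon^{-j}$ on $G_K$, where $j=(p-1)/d$ for some $2\le d\le n$.

Consider a place above $p$ where $\pi_1$ is unramified. By Fontaine–Laffaille theory, the inertial characters of $\bar r$ there are of the form $\omega_f^{-\sum a_ip^i}$ with all $a_i\in[0,n-1]$. Twisting by $\bar\varepsilon^{-j}$ adds $j$ to each digit. Since $p>N^2$, the new digits lie in $[n,p-2]$. This is a contradiction, and the claim follows.

By Lemma 4.2, $\bar\rho_1$ is irreducible on $G_{K(\zeta_p)}$. Both $\rho_i$ are potentially crystalline above $p$. After a suitably disjoint solvable base change, Lemma 3.1(3) gives $\rho_1\sim\rho_2$ at every finite place. We conclude by (M) and (S). ∎

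### Step 5: the chain

Put $B=\max_{p\in\Sigma}B_p$ and $D=D(n,B)$. Let $L/\mathbb Q$ be a finite Galois extension containing the field $L_0$ of Theorem 6.1, and all extensions of $K$ of degree at most $D$ that are unramified outside $\Sigma$. Choose $s\in\{2,3\}$, satisfying (6.1) if $n$ is even.

Apply Lemma 7.2 to the pair $\pi,\pi^0$, $s$ times in succession. At the $i$-th application, take $t_i$ admissible for both current pairs $(\pi,\sigma)$ and $(\pi^0,\sigma)$. Then take $q_i,q_i'>q_0(n,t_i)$. Choose all these primes distinct and outside $\Sigma$.

By $(*)$, we may now assume that $\pi$ and $\pi^0$ lie in one set $\mathcal A\subset\mathcal C$ as in Theorem 6.1. That theorem joins them by a chain in $\mathcal A$. We check that Proposition 8.1 applies to each congruence in the chain. Let $p$ be its residue characteristic.

If $p\in\Sigma$, then Lemma 7.3 gives hypothesis (1).

Suppose $p\notin\Sigma$. For some $i\in\{1,2\}$ we have $p\notin\{t_i,q_i\}$. Then $\bar r$ is irreducible on a decomposition group at $w_i$, and hence on $G_K$. Members of $\mathcal A$ ramify at no more than two places above $p$, and they do so only when $p$ splits completely in $F$. Since $F^+\ne\mathbb Q$, they are unramified at some place above $p$.

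At the unramified places above $p$, Lemma 3.1(2c) gives the relation $\approx$. At the ramified ones, $p$ is some $q_i$ or $q_i'$, and Proposition 3.3 gives it. So hypothesis (2) holds.

Therefore $\mathrm P(\pi^0,\sigma)$ implies $\mathrm P(\pi,\sigma)$. This proves the existence of $\Pi$.

### Step 6: local compatibility

Return to the original $F,K,\pi,\sigma$. Compatibility at finite places follows from (G). At an infinite place, the restriction of the parameter to $\mathbb C^\times$ is determined by the Hodge–Tate weights and purity.

At a real place, regularity shows that both parameters are sums of two-dimensional irreducible representations and at most one character. That character is determined by the determinant. The determinants agree, because they come from Hecke characters that agree at all finite places. This completes the proof of Theorem A. ∎

## 9. Proofs of the corollaries

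We use [PT, Theorem 1.7]. For a RAP $\pi$, there are a CM coefficient field and a set of primes $l$ of density one such that the $\lambda$-adic representation of $\pi$ is irreducible for every conjugation-invariant $\lambda\mid l$.

Given finitely many $\pi_i$, take a Galois CM field containing all these coefficient fields. Consider the primes whose Frobenius in it is complex conjugation. We obtain a set of positive density on which all the $r_l(\pi_i)$ are irreducible.

Suppose $\pi_i$ is primitive. The restriction of $r_l(\pi_i)$ to an open normal subgroup is multiplicity-free, by regularity. So for these $l$, Clifford theory shows that $r_l(\pi_i)$ is Lie irreducible.

Corollary C is now Theorem A with $m=1$ and $\sigma$ trivial. Corollary B follows by induction on $k$ from Theorem A with $K=F$ and Lemma 2.1.

In Corollary D, $f$ is automatically polarizable. If it is not dihedral, it is primitive, and Corollaries B and C apply. If it is dihedral, both assertions follow from quadratic base change and automorphic induction [AC]. ∎
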